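\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\K}{{\sf K}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\git}{/\!\!/}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
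\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}

\title{Symplectic McKay equivalence without quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction.}

Fix an algebraically closed field $\K$ of characteristic zero, a
symplectic $\K$-vector space $(V,\omega)$ of dimension $d$, and a
finite subgroup $\Gamma\subset Sp(V)$. Let $\pi:X\to V/\Gamma$ be a
symplectic resolution: $X$ is smooth, $\pi$ is projective and
birational, and $\omega$ extends to a non-degenerate form on $X$.
(Projectivity is part of the set-up in \cite{BK} as well; see
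Sections 4 and 6.1 there.) We give a short proof of the following
theorem of Bezrukavnikov and Kaledin \cite{BK}.

\begin{theorem}\label{main}
The triangulated categories $D^b(\Coh(X))$ and $D^b(\Coh^\Gamma(V))$
are equivalent by an $\cO_V^\Gamma$-linear functor.
\end{theorem}

The case $d=2$ goes back to \cite{GV} and \cite{KV}. For the Hilbert
scheme of points in the plane, the theorem follows from the work of
Haiman \cite{H} and of Bridgeland, King and Reid \cite{BKR}. The
proof of the general case in \cite{BK} reduces $X$ modulo a large
prime and quantizes it, using Hamiltonian reduction and an
obstruction theory. It then untwists the resulting Azumaya algebra
and lifts a vector bundle back to characteristic zero. The later
general constructions known to us, \cite{Ka2} and \cite{L2}, also
rest on quantization in positive characteristic.

As noted in \cite{BK}, the method of \cite{BKR} would suffice if $X$
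were known to be a moduli space of $\Gamma$-constellations; but there
this description is available only as a consequence of the theorem.
We obtain it directly, over $\C$.

The tool is an identity between traces of matrices. For a stability
condition supported on symplectic reflections, it shows that a stable
constellation becomes a simple module over a symplectic reflection
algebra when one adds to its matrices their adjoints. Such simple
modules form an irreducible variety of dimension $d$. It follows that
a natural one-parameter family of moduli spaces has an irreducible
special fibre. We choose the stability condition to match an ample
line bundle on $X$, and adjunction identifies the special fibre with
$X$. Since $X$ is smooth, so is the general fibre. Therefore all the
deformed modules are simple, all semistable constellations are
stable, and $X$ carries a universal family.

The equivalence so obtained is explicit: its kernel is the double
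dual of the pullback to $X$ of the $\cO_V^\Gamma$-module $\cO_V$.

Besides textbook algebraic geometry, including
Grauert--Riemenschneider vanishing, we quote four results, each
stated where it is first needed. Two are also used in \cite{BK}: the
semismallness of $\pi$, and the McKay correspondence for surfaces.
The third is King's construction of moduli of representations. The
fourth consists of two basic properties of symplectic reflection
algebras, which hold for every $\Gamma$, whether or not a resolution
exists. No statement proved in \cite{BK} is used.

\subsection{Notations.}

We identify $V$ with $V^*$ by $\omega$, and sheaves on an affine
variety with modules. Put $Y=V/\Gamma$ and $A=\cO_V\#\Gamma$, so that
$\Coh^\Gamma(V)$ is the category of finitely generated $A$-modules;
its bounded derived category is $D^b(A)$. The ring
$\cO_Y=\cO_V^\Gamma$ is normal and Gorenstein, and $\cO_V$ and $A$
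are maximal Cohen--Macaulay modules over it. Let $Y_0\subset Y$ be
the set of free orbits. Its complement has codimension $\geq2$, and
over $Y_0$ we have $A=\End_{\cO_Y}(\cO_V)$. Since $\pi$ preserves
volume forms, it maps $X_0=\pi^{-1}(Y_0)$ isomorphically to $Y_0$. By
\cite[Proposition 4.4]{Ka1} or \cite[Theorem 2.8]{V2}, $\pi$ is
semismall:
\begin{equation}\label{small}
\dim X\times_YX=d.
\end{equation}
We write $R$ for the regular representation of $\Gamma$, and $e$ for
the averaging idempotent. The set of symplectic reflections is
$S=\{s\in\Gamma\mid\dim V/V^s=2\}$. Finally, we set
$$
\cP=(\pi^*\cO_V)^{\vee\vee},
$$
where $\cO_V$ is regarded as a sheaf on $Y$. This is a reflexive
sheaf on $X$ with an action of $A$, and $\cP^\Gamma=\cO_X$. Its fibre
at a closed point $x$ is denoted by $\cP_x$.

\subsection{Attributions.}

Section~\ref{fam} is a variant of the argument of \cite{BKR}; see
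also \cite{VdB}. The equations of Section~\ref{rot} are due to
Kronheimer \cite{Kr} for $d=2$, and were studied for commuting
matrices in any dimension by Sardo Infirri \cite{S}. The proof of
Proposition~\ref{rotation} imitates Verbitsky's argument for
hyperholomorphic bundles \cite{V1}. Rotation between resolutions and
Calogero--Moser spaces is discussed in the introduction to \cite{EG}.

A procedure called rotation, which produces $A$-modules from
representations of symplectic reflection algebras, is treated in the
recent preprint \cite{NH}, whose author introduced it in earlier
work. We have seen only an excerpt of \cite{NH} and cannot say how
far the overlap extends. We claim no priority for Section~\ref{rot};
what we offer is the passage from rotation to Theorem~\ref{main}.

Matching a stability condition with an ample bundle is the strategy
of Craw and Ishii \cite{CI}. The role of codimension two, and of
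symplectic reflection algebras, in the study of the bundles of
\cite{BK} was brought out by Losev \cite{L1}. Gordon and Smith
\cite{GS} used a family of moduli spaces like that of
Section~\ref{defo} in the opposite direction, to deform a known
equivalence for wreath products. Lemma~\ref{simple} is a form of
\cite[Theorem 1.7]{EG}, and Lemma~\ref{normal} is the usual proof of
inversion of adjunction, which goes back to Elkik \cite{El}.

\section{Families of constellations.}\label{fam}

This section reduces Theorem~\ref{main} to a statement about the
fibres of $\cP$.

\begin{defn}
A {\em constellation} is an $A$-module isomorphic to $R$ as a
$\Gamma$-module. Let $\theta$ be an additive integer-valued function
on representations of $\Gamma$ with $\theta(R)=0$. A constellation is
{\em $\theta$-stable} (resp.\ {\em semistable}) if $\theta(E)>0$
(resp.\ $\theta(E)\geq0$) for each of its proper nonzero submodules
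$E$.
\end{defn}

A nonzero map between $\theta$-stable constellations is an
isomorphism, as one sees by evaluating $\theta$ on its kernel and
image.

\begin{prop}\label{bkr}
Suppose that $\cP$ is locally free, and that for each $x\in X$ only
finitely many $y\in X$ satisfy $\Hom_A(\cP_y,\cP_x)\neq0$. Then
$$
\Phi:D^b(\Coh(X))\to D^b(A),\qquad\Phi(\cF)=R\pi_*(\cP\otimes\cF),
$$
is an $\cO_Y$-linear equivalence.
\end{prop}

The substance of Theorem~\ref{main} is therefore the following
statement, to which Sections \ref{rot}--\ref{last} are devoted.

\begin{theorem}\label{stable}
Let $\K=\C$. Then $\cP$ is locally free, and for a suitable $\theta$
all its fibres are $\theta$-stable constellations. Each isomorphism
class occurs at only finitely many points of $X$.
\end{theorem}

\subsection{Proof of Proposition~\ref{bkr}.}

The Koszul complex, with terms
$A\otimes_{\K[\Gamma]}(\Lambda^iV\otimes A)$, is a projective
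resolution of length $d$ of the bimodule $A$. So $A$ has finite
global dimension, and $\Phi$ has the left adjoint
$\Psi=\cP^\vee\otimes^L_A-$. The kernel of $\Psi\Phi$ is a complex
$\cQ$ of vector bundles on $X\times X$, with
$$
\cQ^{-i}=\bigl(\cP^\vee\boxtimes(\Lambda^iV\otimes\cP)\bigr)^\Gamma,
\qquad0\leq i\leq d.
$$
Its degree zero cohomology is $\cH=\cP^\vee\boxtimes_A\cP$, and the
counit of the adjunction is induced by the surjective evaluation map
$\cH\to\cO_\Delta$.

For $a\in\cO_Y$ the function $a\otimes1-1\otimes a$ kills the
cohomology of $\cQ$, because $a$ is central in $A$. Thus $\cQ$ is
exact outside $X\times_YX$, which has codimension $d$ by
\eqref{small}. On a smooth variety, a complex of vector bundles in
degrees $[-d,0]$ which is exact outside codimension $d$ is exact in
negative degrees (the acyclicity lemma, \cite[Lemma 20.11]{Ei}). So
$\cQ$ resolves $\cH$. By the Auslander--Buchsbaum formula, $\cH$ has
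no nonzero subsheaf with support of dimension $<d$.

The fibre of $\cH$ at $(x,y)$ is dual to $\Hom_A(\cP_y,\cP_x)$, so
the support of $\cH$ is quasi-finite over the first factor $X$. Over
$X_0$ the map $\cH\to\cO_\Delta$ is an isomorphism, since there $A$
is the endomorphism algebra of $\cP$. The kernel of this map thus has
support of dimension $<d$, and is zero. Hence the counit
$\Psi\Phi\to{\rm id}$ is an isomorphism.

Since $A$ generates $D^b(A)$, it remains to show that the unit
$u:A\to\Phi\Psi A$ is an isomorphism. Grauert--Riemenschneider
vanishing gives $R\pi_*\cO_X=\cO_Y$, so we have a trace map
$$
\Phi\Psi A=R\pi_*(\cP\otimes\cP^\vee)\to\cO_Y.
$$
By adjunction it corresponds to a morphism
$\Phi\Psi A\to\RHom_{\cO_Y}(A,\cO_Y)$ in $D^b(A)$. The target is the
module $A^\vee=\Hom_{\cO_Y}(A,\cO_Y)$, as $A$ is maximal
Cohen--Macaulay. The composite with $u$ is the trace form
$A\to A^\vee$. This map of reflexive modules is invertible over
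$Y_0$, hence invertible. So $u$ splits: $\Phi\Psi A=A\oplus C$. Now
$\Psi(u)$ is invertible because the counit is, and so $\Psi C=0$.
Then $\Hom(C,\Phi\Psi A)=\Hom(\Psi C,\Psi A)=0$, which forces $C=0$.
\qed

\section{Rotation.}\label{rot}

From here until Subsection~\ref{field} the ground field is $\C$. The
resolution $X$ plays no part in this section.

\subsection{The equations.}

Since $\Gamma$ lies in a maximal compact subgroup of $Sp(V)$, it
commutes with an antilinear map $j:V\to V$ such that $j^2=-1$ and
$\omega(u,jv)$ is a positive definite Hermitian form. Then
$\omega(ju,jv)=\overline{\omega(u,v)}$. Fix an orthonormal basis
$v_1,\dots,v_d$ of $V$. Give $R$ its standard Hermitian form, and put
$|T|^2=\tr(TT^*)$ for $T\in\End R$.

\begin{defn}
A {\em parameter} is a central element
$\zeta=\sum_{s\in S}c(s)s$ of $\C[\Gamma]$ such that
$\theta(E)=\tr(\zeta|_E)$ is an integer for every representation $E$.
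\end{defn}

Fix a parameter. We have $\theta(R)=0$. Moreover $\zeta$ acts on
irreducible representations by real scalars, so
$c(s^{-1})=\overline{c(s)}$. For $s\in S$ let $\omega_s$ be the
pullback of $\omega$ under the projection $V\to(1-s)V$ along $V^s$,
and put $\kappa=\sum_sc(s)\,\omega_s\otimes s$. This is a $2$-form on
$V$ with values in $\C[\Gamma]\subset\End R$, and
\begin{equation}\label{kappa}
\kappa(ju,jv)=\kappa(u,v)^*,\qquad\sum_i\kappa(v_i,jv_i)=2\zeta.
\end{equation}

Let $\BB=\Hom_\Gamma(V,\End R)$. We regard $B\in\BB$ as an element of
degree one in the algebra $\Lambda^\bullet V^*\otimes\End R$, so that
$B^2(u,v)=[B(u),B(v)]$. Define $B^\dagger\in\BB$ and
$\mu(B)\in\End_\Gamma R$ by
$$
B^\dagger(v)=-B(jv)^*,\qquad\mu(B)=\sum_i[B(v_i),B(v_i)^*].
$$
The map $\dagger$ is antilinear, and $B^{\dagger\dagger}=-B$. The
$2$-form $F_B=BB^\dagger+B^\dagger B$ is given by
$F_B(u,v)=[B(u),B^\dagger(v)]+[B^\dagger(u),B(v)]$, whence
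\begin{equation}\label{F}
F_B(ju,jv)=F_B(u,v)^*,\qquad\sum_iF_B(v_i,jv_i)=2\mu(B).
\end{equation}
For $t\in\C$ and $r\in{\mathbb R}$, put
$$
N(t,r)=\{B\in\BB\mid B^2=t\kappa,\ \mu(B)=r\zeta\}.
$$

\begin{prop}\label{rotation}
If $B\in N(t,r)$ and $z\in\C$, then $B+zB^\dagger\in N(t',r')$, where
$$
t'=t+rz-\bar tz^2,\qquad r'=(1-|z|^2)r-2(\bar zt+z\bar t).
$$
\end{prop}

\begin{proof}
Write $F=F_B$ and $B'=B+zB^\dagger$. Taking adjoints in
$B^2=t\kappa$ gives $(B^\dagger)^2=-\bar t\kappa$. Since
$(B')^\dagger=B^\dagger-\bar zB$, we get
$$
(B')^2=t\kappa+zF-\bar tz^2\kappa,\qquad
F_{B'}=(1-|z|^2)F-2(\bar zt+z\bar t)\kappa.
$$
By \eqref{kappa} and \eqref{F}, it suffices to prove that
$D=F-r\kappa$ is zero. We first check that three scalar $4$-forms
vanish.
\begin{enumerate}
\item $\tr\kappa^2=0$. Indeed, the trace of $ss'$ on $R$ is zero
unless $s'=s^{-1}$, and
$\omega_s\wedge\omega_{s^{-1}}=\omega_s\wedge\omega_s=0$.
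\item $\tr F^2=0$. Indeed, $B'$ is odd, so cyclicity of the trace
gives $\tr(B')^4=0$ for all $z$. The coefficient of $z^2$ is
$\tr F^2-2|t|^2\tr\kappa^2$.
\item $\tr(\kappa F)=0$. Indeed, if $u\in V^s$, then $B(u)$ and
$B^\dagger(u)$ commute with $s$, so $\tr(sF(u,v))=0$ for all $v$.
Thus $\tr(sF)$ and $\omega_s$ both come from the plane $V/V^s$, and
their wedge product is zero.
\end{enumerate}
Consequently $\tr D^2=0$. On the vectors $u,ju,v,jv$ this reads
$$
\tr\bigl(D(u,ju)D(v,jv)-D(u,v)D(ju,jv)+D(u,jv)D(ju,v)\bigr)=0.
$$
By \eqref{kappa} and \eqref{F}, $D(ju,jv)=D(u,v)^*$ and
$D(ju,v)=-D(u,jv)^*$. Therefore
$$
|D(u,v)|^2+|D(u,jv)|^2=\tr\bigl(D(u,ju)D(v,jv)\bigr).
$$
Sum over $u=v_1,\dots,v_d$. The right-hand side gives zero, since
$\sum_iD(v_i,jv_i)=2\mu(B)-2r\zeta=0$. So $D=0$.
\end{proof}

\subsection{Moduli spaces.}\label{king}

Let $H$ be the quotient of $T(V)[t]\#\Gamma$, with $t$ a central
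variable, by the relations
$$
uv-vu=t\kappa(u,v),\qquad u,v\in V.
$$
It is graded by $\deg V=1$, $\deg t=2$, and $H/tH=A$. The $H$-module
structures on the $\Gamma$-module $R$ form the (reduced) variety
$$
\cN=\{(B,t)\in\BB\times\C\mid B^2=t\kappa\}.
$$
Stability of these modules is defined as for constellations. The
group $G=\Aut_\Gamma(R)$ acts by conjugation, and its unitary
subgroup $G_c$ commutes with $\dagger$.

The space $\BB$ is a space of representations of the McKay quiver.
We use the following results of King \cite[\S\S2--6]{Ki}; see also
\cite[\S2]{CI}. Let $\cN'\subset\BB\times\C$ be closed and
$G$-stable.
\begin{itemize}
\item[(K1)] The semistable points of $\cN'$ have a good quotient
$\cN'\git_\theta G$, projective over the affine quotient
$\cN'\git G$. The isomorphism classes of stable points form an open
subset in it. This subset carries a universal family, unique up to a
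twist by a line bundle, because $\dim R^\Gamma=1$.
\item[(K2)] There is an ample line bundle on $\cN'\git_\theta G$
whose pullback, under the map defined by any family $\cF$ of stable
points, is a positive power of
$$
L_\theta(\cF)=\bigotimes_{\tau\in{\rm Irr}(\Gamma)}
\bigl(\det\Hom_\Gamma(\tau,\cF)\bigr)^{\theta(\tau)}.
$$
\item[(K3)] The points with $\mu(B)=\zeta$ are semistable, and
$(\cN'\cap\{\mu=\zeta\})/G_c\to\cN'\git_\theta G$ is bijective.
Likewise $(\cN'\cap\{\mu=0\})/G_c\to\cN'\git G$ is bijective.
\end{itemize}
The bijections in (K3) are proper in the classical topology, hence
are homeomorphisms. Indeed, the map $\BB\to\End R\times\BB\git G$
with first component $\mu$ is given by homogeneous functions of
positive degree. By (K3) their only common zero is $0$, so this map
is proper.

Let $M=(\cN\cap\{t=0\})\git_\theta G$ be the moduli space of
semistable constellations, and let $M^s\subset M$ be its stable part.

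Call $B\in\BB$ {\em irreducible} if it commutes with no orthogonal
projector $p\in\End_\Gamma R$ other than $0$ and $1$. An orthogonal
projector commuting with $B$ also commutes with $B^\dagger$. For
$B'=B+zB^\dagger$ we have $B'-z(B')^\dagger=(1+|z|^2)B$, so $B'$ is
irreducible if and only if $B$ is. If $B\in N(t,r)$, and $p$ is the
orthogonal projector onto a submodule $E$, then
$$
r\theta(E)=\tr(p\mu(B))=\sum_i|pB(v_i)(1-p)|^2,
$$
and the right-hand side vanishes exactly when $p$ commutes with $B$.
So on $N(t,r)$ {\em irreducible means stable if $r>0$, and simple if
$r=0$}.

\begin{corr}\label{homeo}
There is a homeomorphism $M\cong(\cN\cap\{t=1\})\git G$ under which
$M^s$ corresponds to the set of simple modules.
\end{corr}

\begin{proof}
By Proposition~\ref{rotation}, $B\mapsto B+B^\dagger$ is a
$G_c$-equivariant homeomorphism $N(0,1)\to N(1,0)$, with inverse
$B\mapsto\frac12(B-B^\dagger)$. It preserves irreducibility. Now
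apply (K3).
\end{proof}

\section{The resolution in codimension two.}\label{two}

We now choose the parameter, using only the theory of surfaces.

\begin{prop}\label{choice}
There exist a parameter $\zeta$, an ample line bundle $L$ on $X$, and
an open set $Y_1\supset Y_0$ in $Y$, with preimage $X_1\subset X$,
such that
\begin{enumerate}
\item $X\setminus X_1$ has codimension $\geq2$;
\item $\cP|_{X_1}$ is locally free, and its fibres are
$\theta$-stable constellations;
\item $L_\theta(\cP|_{X_1})\cong L|_{X_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_\alpha$ run over the distinct subspaces $V^s$, $s\in S$. Let
$W_\alpha$ be the plane orthogonal to $V_\alpha$, and
$\Gamma_\alpha\subset SL(W_\alpha)$ the pointwise stabilizer of
$V_\alpha$. The sets $\Gamma_\alpha\setminus\{1\}$ partition $S$.

Let $T_\alpha\to W_\alpha/\Gamma_\alpha$ be the minimal resolution.
The McKay correspondence \cite{GV}, \cite{AV} says the following. The
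pullback of $\cO_{W_\alpha}$ to $T_\alpha$, modulo torsion, is a
vector bundle $\cP_\alpha=\bigoplus_\rho\rho\otimes\cR_\rho$, where
$\rho$ runs over ${\rm Irr}(\Gamma_\alpha)$ and $\cR_\rho$ has rank
$\dim\rho$. The exceptional curves $C_\rho$ can be labelled by the
nontrivial $\rho$ so that
$\deg(\cR_{\rho'}|_{C_\rho})=\delta_{\rho\rho'}$.

Consider the open subset of
$V/\Gamma_\alpha=(W_\alpha/\Gamma_\alpha)\times V_\alpha$ formed by
the vectors whose stabilizer in $\Gamma$ lies in $\Gamma_\alpha$. It
is \'etale over $Y$, and the sheaf $\cO_V$ on $Y$ pulls back to
$\Ind_{\Gamma_\alpha}^\Gamma\cO_V$. These charts and $Y_0$ cover $Y$
outside codimension $4$. The local ring of a chart at the generic
point of $V_\alpha$ has dimension two, so its only crepant resolution
is the minimal one. Hence, on removing from $Y$ a closed subset of
codimension $\geq3$, we obtain an open set $Y_1\supset Y_0$ over
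which $X$ and $\cP$ become, in each chart,
$$
T_\alpha\times V_\alpha\qquad\text{and}\qquad
\Ind_{\Gamma_\alpha}^\Gamma(\cP_\alpha\boxtimes\cO_{V_\alpha}).
$$
In particular, $\cP|_{X_1}$ is locally free. A divisor lying over
$Y\setminus Y_1$ would have fibres of dimension $\geq2$, contrary to
\eqref{small}. This proves (i).

Take any ample $L$, and let $\ell_\rho>0$ be its degree on
$C_\rho\times\{v\}$, for $v\in V_\alpha$ in the chart over $Y_1$;
this does not depend on $v$. Let $\zeta_\alpha$ be the central
element of $\C[\Gamma_\alpha]$ with trace
$\ell_\rho/[\Gamma:\Gamma_\alpha]$ on each nontrivial $\rho$, and
trace zero on the regular representation. It is supported on
$\Gamma_\alpha\setminus\{1\}$. The construction is compatible with
conjugation by $\Gamma$, so $\zeta=\sum_\alpha\zeta_\alpha$ is
central in $\C[\Gamma]$. Its traces are rational, and it is a
parameter once we replace $L$ by a power. The formula for an induced
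character gives
\begin{equation}\label{ind}
\theta(\Ind\rho)=[\Gamma:\Gamma_\alpha]\tr(\zeta_\alpha|_\rho)
=\ell_\rho>0\qquad\text{for nontrivial }\rho.
\end{equation}

The fibres of $\cP$ over $X_0$ are simple constellations. Any other
fibre over $X_1$ is $\Ind E$, where $E$ is a quotient of $\cO_V$,
regular as a $\Gamma_\alpha$-module, and supported at a vector with
stabilizer $\Gamma_\alpha$. The translates of $E$ have disjoint
supports, so each submodule of $\Ind E$ is induced from a submodule
$E'\subset E$. If $E'\neq E$, then $E'$ misses the generator $1$,
which spans the invariants of $E$. Thus \eqref{ind} gives (ii).

The degree of $L_\theta(\cP|_{X_1})$ on $C_\rho\times\{v\}$ is
$\sum_\tau\theta(\tau)\dim\Hom_\Gamma(\tau,\Ind\rho)=\ell_\rho$.
Since $\Pic(Y_0)=\Hom(\Gamma,\C^*)$ is finite, for some $m>0$ we have
$(L_\theta(\cP|_{X_1})\otimes L^{-1})^m\cong\cO(D)$ with $D$
supported on $X_1\setminus X_0$. This divisor has degree zero on all
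the curves $C_\rho\times\{v\}$. The intersection matrix of the
$C_\rho$ is negative definite, so $D=0$. Replacing $(L,\zeta)$ by
$(L^m,m\zeta)$ gives (iii).
\end{proof}

\section{Deformation of the resolution.}\label{defo}

Fix the data of Proposition~\ref{choice}. In this section we realize
$X$ as the special fibre of a family of moduli spaces of $H$-modules.

\subsection{The affine family.}

Etingof and Ginzburg \cite[Theorems 1.3 and 1.6]{EG} prove that
$H/(t-1)$, their algebra ${\sf H}_{0,c}$, has associated graded
algebra $A$, and that $e{\sf H}_{0,c}e$ is commutative. In
homogeneous form: {\em $H$ is free over $\C[t]$, and $Z=eHe$ is
commutative}.

Modulo $t$, the graded ring $Z$ becomes $\cO_Y$, and the graded
$Z$-modules $He$ and $eH$ become $\cO_V$. Hence $Z$ is a finitely
generated Gorenstein domain of dimension $d+1$, and $He$ and $eH$ are
maximal Cohen--Macaulay modules. In particular they are torsion-free,
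and locally free on the smooth locus of the cone $\cY=\Spec Z$. This
cone contains $Y$ as the Cartier divisor $t=0$, so it is smooth along
$Y_0$; thus both modules have rank $|\Gamma|$. The fibre
$\cY\cap\{t=1\}$ is irreducible of dimension $d$, since its ring of
functions has associated graded ring $\cO_Y$.

Each component of a closed conical subset of $\cY$ contains the
vertex, and so meets $Y$. Hence {\em a closed conical subset disjoint
from $Y_0$ has codimension $\geq2$}. Applied to the singular locus,
this shows that $\cY$ is normal.

The action of $Z$ on the line $eR$ defines a $G$-invariant morphism
$q:\cN\to\cY$. Let $\cY^\circ\subset\cY$ be the conical open set
where the multiplication pairing $eH\times He\to Z$ has rank
$|\Gamma|$, and put $\cN^\circ=q^{-1}(\cY^\circ)$.

\begin{lemma}\label{simple}
\begin{enumerate}
\item $\cY^\circ$ contains the smooth locus of $\cY$.
\item $\cN^\circ$ is the set of simple modules in $\cN$.
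\item The fibres of $\cN^\circ\to\cY^\circ$ are single $G$-orbits,
and this map has sections locally in the Zariski topology.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $Y_0$, $A$ is a matrix algebra and $e$ is an idempotent of rank
one. So $Y_0\subset\cY^\circ$, and $\cY\setminus\cY^\circ$ has
codimension $\geq2$. On the smooth locus this complement is locally
the zero set of a determinant, which gives (i).

Near $y\in\cY^\circ$, the pairing splits off free summands of full
rank from $He$ and $eH$. So both modules are free there, and the
pairing is perfect. The fibre $(He)_y$ is an $H$-module generated by
$e$, and any nonzero vector in it is carried to $e$ by an element of
$eH$. It is therefore simple. It is isomorphic to $R$ as a
$\Gamma$-module, because this holds on $Y_0$ and $\cY^\circ$ is
connected.

Now take any point of $\cN$, with image $y\in\cY$. A nonzero vector
in $eR$ gives a nonzero $H$-linear map $(He)_y\to R$. If
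$y\in\cY^\circ$, this is an isomorphism. Conversely, suppose that $R$
is simple, so that the map is onto. The kernel of the pairing in
$(He)_y$ is a submodule killed by $e$, and so maps to zero. Hence the
pairing has rank $|\Gamma|$ at $y$. This proves (ii) and the first
half of (iii). Local $\Gamma$-equivariant trivializations of $He$
give the sections.
\end{proof}

\subsection{The projective family.}

By Lemma~\ref{simple}, the closure $\overline{\cN^\circ}$ is
irreducible, and
$$
Z\subset\cO(\overline{\cN^\circ})^G\subset\cO(\cN^\circ)^G
=\cO(\cY^\circ)=Z.
$$
So $\cM=\overline{\cN^\circ}\git_\theta G$ is projective over $\cY$.
The map $\cM\to\cY$ is an isomorphism over any open set above which
all points are semistable. This applies to $\cY^\circ$. It also
applies to $\{t\neq0\}$: by \eqref{kappa} we have
$2t\zeta=\sum_i[B(v_i),B(jv_i)]$, so there $\theta$ vanishes on every
submodule.

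Let $\cX$ be the normalization of $\cM$. The projective map
$f:\cX\to\cY$ is again an isomorphism over
$\cY^\circ\cup\{t\neq0\}$. Let $\cM_0\subset M$ be the zero set of
$t$ in $\cM$, and let $X'$ be the zero scheme of $t$ in $\cX$. Both
contain $Y_0$ as an open subset.

\begin{theorem}\label{fibre}
The $Y$-schemes $X'$ and $X$ are isomorphic.
\end{theorem}

We prove in turn that $X'$ is irreducible, that it is normal, and
that it agrees with $X$ in codimension one.

\begin{lemma}\label{irred}
$\cM_0$ is irreducible.
\end{lemma}

\begin{proof}
By Corollary~\ref{homeo} and Lemma~\ref{simple}, $M^s$ is
homeomorphic to $\cY^\circ\cap\{t=1\}$, which is irreducible of
dimension $d$. The dimension of a complex variety, and the number of
its components of that dimension, can be read from its top nonzero
cohomology group with compact supports. So $\overline{M^s}$ has
dimension $d$, and only one component of that dimension. As $\cM_0$
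has pure dimension $d$, it suffices to show that
$\cM_0\subset\overline{M^s}$.

Any $m\in\cM_0$ is a limit of classes of simple $H$-modules.
Represent these by irreducible elements $B_k\in N(t_k,1)$. Since the
map in (K3) is proper, we may assume that the $B_k$ converge to an
element $B\in N(0,1)$ representing $m$. As $t_k\to0$, the equations
$t_k+z-\bar t_kz^2=0$ have roots $z_k\to0$. By
Proposition~\ref{rotation}, $B_k+z_kB_k^\dagger$ lies in $N(0,r_k)$,
with $r_k\to1$. These elements are irreducible, so for large $k$ they
are stable constellations, and they converge to $B$.
\end{proof}

Thus $\cM_0\setminus Y_0$ has dimension $<d$, and so does
$X'\setminus Y_0$. The divisor of $t$ on $\cX$ is therefore the
closure of $Y_0$, with multiplicity one. Since $\cX$ is normal, $X'$
is integral.

As $Z$ is a positively graded Gorenstein ring, the smooth locus of
$\cY$ carries a nowhere vanishing $(d+1)$-form $\Sigma$. We have just
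seen that $f$ is a local isomorphism at the generic point of every
divisor of $\cX$. So the divisor of $\Sigma/t$ on $\cX$ is $-X'$. The
residue $\sigma$ of $\Sigma/t$ is a nowhere vanishing $d$-form on
$Y_0$, hence a constant multiple of $\omega^{d/2}$. Thus $\sigma$
extends to a nowhere vanishing form on $X$.

\begin{lemma}\label{normal}
$X'$ is normal, and $\sigma$ is regular and nowhere vanishing on its
smooth locus.
\end{lemma}

\begin{proof}
Choose a resolution $h:\wt\cX\to\cX$ on which the strict transform
$\wt X$ of $X'$ is smooth. The birational map $\wt X\dashrightarrow X$
over $Y$ is defined in codimension one, so $\sigma$ is regular on
$\wt X$. Let $U\subset\cX$ be affine open, and let $\varphi$ be a
regular function on $\wt X\cap h^{-1}(U)$. Consider the residue
sequence
$$
0\to K_{\wt\cX}\to K_{\wt\cX}(\wt X)\to K_{\wt X}\to0.
$$
By Grauert--Riemenschneider vanishing, $R^1h_*K_{\wt\cX}=0$. So
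$\varphi\sigma$ is the residue of a section of $K_{\wt\cX}(\wt X)$
over $h^{-1}(U)$. Write this section as $\psi\Sigma/t$. The rational
function $\psi$ has no pole along any divisor of $U$, so it is
regular on $U$, and $\varphi=\psi|_{X'}$. Therefore
$h_*\cO_{\wt X}=\cO_{X'}$, and $X'$ is normal.

At a smooth point of the Cartier divisor $X'$, the variety $\cX$ is
smooth and $\Sigma$ is a generator of $K_{\cX}$. So $\sigma$ is a
generator of $K_{X'}$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibre}]
The family $\cP|_{X_1}$ defines a morphism $X_1\to M$. It is the
identity on $Y_0$, so it maps $X_1$ dominantly to $\cM_0$. By
Lemma~\ref{normal}, $X'$ is the normalization of $\cM_0$. We
therefore obtain a birational morphism
$$
g:X_1\to X'_1=X'\times_YY_1
$$
of varieties proper over $Y_1$. By (K2) and
Proposition~\ref{choice}~(iii), there is an ample bundle $L'$ on $X'$
with $g^*L'\cong L^m|_{X_1}$ for some $m>0$. So $g$ contracts no
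curve. It is thus finite, and it is an isomorphism because $X'$ is
normal.

Let $E\subset X'$ be a prime divisor. The birational map
$X'\dashrightarrow X$ is defined at a general point of $E$. It is
\'etale there, since $\sigma$ is a volume form on both sides. So it
takes $E$ to a divisor of $X$, which meets $X_1$ by
Proposition~\ref{choice}~(i). Hence $E$ meets $X'_1$.

Thus $X_1\cong X'_1$ has complement of codimension $\geq2$ in each of
the normal varieties $X$ and $X'$. Both are projective over $Y$, so
both equal $\Proj\bigoplus_{k\geq0}H^0(X_1,L^{mk})$.
\end{proof}

\section{The equivalence.}\label{last}

\subsection{Proof of Theorem~\ref{stable}.}

By Theorem~\ref{fibre}, the Cartier divisor $X'$ is smooth, so $\cX$
is smooth along it. Therefore
$$
\Sing(\cY)\cap\{t\neq0\}=f(\Sing\cX).
$$
The left-hand side is conical and misses the vertex, while the
right-hand side is closed in $\cY$. So this set is empty. By
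Lemma~\ref{simple}, every module in $\cN\cap\{t=1\}$ is simple, and
Corollary~\ref{homeo} gives $M=M^s$.

Hence $M$ carries a universal family, which we normalize so that its
$\Gamma$-invariant part is trivial. Pull it back by the finite
morphism $X\cong X'\to M$. We get a vector bundle on $X$ with an
action of $A$. Its fibres are stable constellations, and each
isomorphism class occurs finitely often. On $X_1$ the morphism
classifies $\cP$, and $\cP^\Gamma=\cO_X$; so this bundle is
$A$-linearly isomorphic to $\cP$ over $X_1$. Both sheaves are
reflexive, and the isomorphism extends to $X$ by
Proposition~\ref{choice}~(i). \qed

\subsection{Arbitrary ground field.}\label{field}

\begin{proof}[Proof of Theorem~\ref{main}]
Over $\C$, the hypotheses of Proposition~\ref{bkr} hold by
Theorem~\ref{stable}, since a nonzero map between stable
constellations is an isomorphism. These hypotheses say that $\cP$ is
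locally free and that the support of $\cP^\vee\boxtimes_A\cP$ is
quasi-finite over $X$. The formation of both sheaves commutes with
extension of the ground field, and each condition holds before such
an extension if and only if it holds after it. The data $V$,
$\omega$, $\Gamma$, $\pi$ are defined over a countable algebraically
closed subfield of $\K$, and this subfield embeds in $\C$. So the
hypotheses hold over $\K$, and $\Phi$ is the required equivalence.
\end{proof}

\begin{remark}
The proof also shows that the Calogero--Moser space $\cY\cap\{t=1\}$
is smooth for the parameter attached in Section~\ref{two} to any
ample bundle on $X$. That the existence of $X$ implies smoothness for
a generic parameter is a theorem of Ginzburg and Kaledin
\cite[Corollary 1.21]{GK}, which we did not use.
\end{remark}

\end{document}
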